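# The Derivational Complexity of Hironaka's Resolution Algorithm

Claude

*Autonomous unpublished manuscript*

### Abstract

We study the number of blow-ups performed by the canonical resolution algorithm in characteristic zero, in the formulations of Bierstone–Milman and of Włodarczyk. Bierstone, Grigoriev, Milman and Włodarczyk bounded the complexity of this algorithm in dimension $n$ by a function in the Grzegorczyk class $\mathcal E^{n+3}$. We show that no single Grzegorczyk class suffices for all dimensions: the number of blow-ups has no primitive recursive bound. This already holds for monomial ideals, where we also give an Ackermannian upper bound, and for irreducible hypersurfaces.

## 1 Introduction

Resolution of singularities rests on a termination proof. Hironaka's argument [7] was turned into canonical algorithms by Villamayor [13], Bierstone and Milman [4, 5], and Włodarczyk [14]. These algorithms blow up the locus where a certain tuple of numbers is maximal, and they stop because this tuple decreases lexicographically. We ask how long this takes.

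The best known general estimate is due to Bierstone, Grigoriev, Milman and Włodarczyk [2], see also [3]. In dimension $n$ the complexity is bounded by a function in $\mathcal E^{n+3}$. They compare this with Hilbert's basis theorem, for which the growth of the class with $n$ is known to be necessary, but for resolution they prove only the upper bound. Elementary bounds are known for curves (see the references in [2]) and for a single monomial [6]. To our knowledge it has remained open whether the algorithm is elementary in general; compare [1].

Our upper bound uses a result from term rewriting. Moser's thesis [11] measures a termination method by the longest derivations it admits. For Knuth–Bendix orders it flattens terms into tuples that decrease lexicographically while their entries grow in a controlled way. This yields an Ackermannian bound, first obtained by Lepper [9]. A rewrite system of Hofbauer [8] has Ackermannian derivations, because a decrease in one component can refill the later ones. We carry the upper bound over to Hironaka's algorithm, and show that a similar refilling occurs there.

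**Example 1.1.** Consider the ideal $(y^a,z^b)$ with $a<b$. After blowing up the origin and removing the exceptional factor, one chart contains $(y^a,z^{b-a})$. So blow-ups can run Euclid's algorithm, and for suitable $a,b$ the order drops about $\log b$ times. Every drop restarts all recursive calls in lower dimension.

The example provides a loop counter. Our main task is to make the algorithm refill the counters of inner loops with the large numbers that it has just produced. We do this inside Hironaka's polyhedra game [12], with the centres dictated by the canonical algorithm. The use of nested loops and transfers between registers is in the spirit of Mayr and Meyer [10].

Section 2 recalls the algorithm and Section 3 states the result. The upper bound is proved in Section 4. Section 5 analyses the treatment of exceptional divisors, Section 6 builds loops, and Section 7 provides two instructions for use in loops. The lower bound follows in Section 8, and we conclude in Section 9.

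## 2 Preliminaries

We work over a field of characteristic zero. Let $V$ be a finite set of variables. For $a\in\mathbb Q^V$ and $S\subseteq V$ put $a(S)=\sum_{v\in S}a_v$. The *degree* of $a$ is $|a|=a(V)$. We identify monomials with their exponent vectors.

**Definition 2.1.** A *position* $(V,A,E)$ consists of a finite set $A\subseteq\mathbb Q_{\ge0}^V$ of *points* and a set $E\subseteq V$ of *exceptional* variables, ordered by age. The other variables are *plain*. A set $S\subseteq V$ is *admissible* for $A$ if $a(S)\ge1$ for all $a\in A$. We call $A$ *singular* if $V$ is admissible.

Given an admissible *centre* $S$, to *play* $x\in S$ is to replace each $a_x$ by $a(S)-1$ and to make $x$ the youngest exceptional variable. For $C\subseteq V$ we set
$$A/C=\Bigl\{\frac{a|_{V\setminus C}}{1-a(C)} \Bigm| a\in A,\ a(C)<1\Bigr\}.$$

Playing $x$ means passing to the $x$-chart of the blow-up of $\{v=0\mid v\in S\}$. For a difference $\delta$ of two points, it replaces $\delta_x$ by $\delta(S)$. Note that $(A/C)/C'=A/(C\cup C')$, and that forming $A/C$ commutes with playing a variable outside $C$ when the centre contains $C$.

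**Definition 2.2.** A *call* of the algorithm on $(V,A,E)$ announces centres as long as $A$ is singular. If $A=\emptyset$, the centre is $\emptyset$. Otherwise let $\omega_x=\min_{a\in A}a_x$ for $x\in E$, let $\omega_v=0$ for plain $v$, and let $\nu=\min_{a\in A}|a-\omega|$.

1. If $\nu=0$ (the *monomial case*), the centre is a minimal set $S$ with $\omega(S)\ge1$. It is selected by a fixed order on subsets that depends only on relative ages. Among singletons this order always prefers the oldest variable, or always the youngest.

2. If $\nu>0$, a *round* begins. Its *companion* $B$ consists of the points $(a-\omega)/\nu$, together with $\omega/(1-\nu)$ if $\nu<1$. Its set of *old* variables is $O:=E$, and a variable leaves $O$ when it is played. A *contact* variable $c$ is chosen in the support of a point of $B$ of degree $1$. The round lasts as long as $B$ is singular.

   At the start of the round, and whenever $O$ changes, a new call on $(V\setminus C,\ B'/C,\ E\setminus O)$ is started. The centres announced are the unions of $C$ with the centres of this call. There are two variants:

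   - (BM) $C=\{c\}$, and $B'$ is $B$ together with the unit vectors of the variables in $O$.
   - (W) $C=O$ if $O\neq\emptyset$, and $C=\{c\}$ otherwise; $B'=B$.

In a *play*, a player chooses a variable from each announced centre. At each step the active calls form a stack. A step is *fresh* if some round begins with it.

**Proposition 2.3** ([5, §§4–6], [14, §3], [2, §§2–3]).

1. Let $A$ generate a monomial ideal $I$. The steps of a play from $(V,A,\emptyset)$ are distinct blow-ups in the canonical principalisation of $I$.
2. The centres, and the data $\nu$ and $O$ of the active calls, do not depend on the choice of contacts.
3. During a round, $\nu$ is constant and $B$ remains the companion of $A$. Each centre contains $O$ and is admissible for $A$ and $B$. When the round ends, $\nu$ drops or $A$ ceases to be singular. Every play is finite.

This is the published algorithm, written out for monomials. A point $a$ stands for the marked ideal $(x^{Na},N)$, where $N$ is a denominator of $a$, and a set of points stands for the sum of these. A contact is a derivative of a monomial of least order, so it defines a hypersurface of maximal contact. The coefficient ideal restricted to $\{C=0\}$ is equivalent to $B/C$, and equivalent marked ideals have the same $\omega$, $\nu$ and resolution. Variant (BM) is that of [5], and (W) is that of [14, 2]. Our proofs apply to either, and we fix one.

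A point $p\in A$ of least degree is called a *pivot*. By Proposition 2.3(3), if $\nu>0$ then every centre $S$ satisfies
$$\operatorname{supp}(p-\omega)\subseteq S\qquad\text{and}\qquad (a-p)(S)\ge0\quad\text{for all }a\in A. \tag{1}$$
At a fresh step every exceptional variable is old in some active call, and hence belongs to the centre.

## 3 Main Result

Let $F_0(s)=2s$ and $F_{k+1}(s)=F_k^{(s)}(s)$, where the superscript denotes iteration. Every primitive recursive function is eventually dominated by some $F_k$.

**Main Theorem.** *For every $k$ there are $n$ and $K$ with the following property. For all sufficiently large $d$, there is an ideal in $n$ variables, generated by $K$ monomials of degree at most $d$, whose canonical principalisation takes at least $F_k(d)$ blow-ups.*

**Corollary 3.1.** *For every $k$ there is $n$ such that, for all sufficiently large $d$, the canonical embedded desingularisation of some irreducible hypersurface of degree at most $d$ in $\mathbb A^n$ takes at least $F_k(d)$ blow-ups. These blow-ups occur before the maximal multiplicity drops for the first time.*

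In particular, the running time of the algorithm has no primitive recursive bound.

## 4 Exploiting the Termination Order

Let $\mathrm{Ack}$ denote the binary Ackermann function. We use the following result of [11, Chapter 5]. A lexicographically decreasing sequence $p_0,p_1,\dots$ in $\mathbb N^\ell$ with $\max p_{t+1}\le2\max p_t+1$ has at most $\mathrm{Ack}(2\ell+8,\max p_0+1)$ steps.

**Proposition 4.1.** *Let $A$ consist of $K$ monomials of degree at most $d$ in $n$ variables, where $d\ge2$. Put $\kappa=(K+n^2+n+2)^n\lceil\log_2d\rceil$. Every play from $(V,A,\emptyset)$ has at most $\mathrm{Ack}(4n+16,2^\kappa+1)$ steps.*

*Proof.* For each call, fix a common denominator $D$ of its points when it starts. List the pairs $(D\nu,|O|)$ of the active calls, using $(0,D|\omega|)$ in the monomial case, and pad with zeros to length $2n+2$. Each step ends a round, shrinks some $O$, or lowers $|\omega|$ in the monomial case. So this tuple decreases lexicographically.

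Suppose a call has $N$ points, and $D$ and all $D|a|$ are at most $M$. Then the next call starts with at most $N+n+1$ points, and its $D$ can be chosen so that the corresponding bound is $M^{N+2}$. A step at most doubles degrees. Hence after $t$ steps all entries are at most $2^{\kappa(t+1)}$.

Replace the $t$-th tuple by $\kappa$ copies, extended by $(\kappa-1-i,\,2^{\kappa(t+1)+i})$ for $0\le i<\kappa$. The cited bound applies with $\ell=2n+4$. ∎

## 5 Old Divisors

Consider a round with $\nu\ge1$. Let $p$ be a pivot at its start, and let $K$ be the set of plain variables in the support of $p$. We assume $K\neq\emptyset$. Number the active calls from this one onwards, and write $O_i$ for the old set of the $i$-th call.

**Lemma 5.1.** *The contacts can be chosen so that the following holds throughout the round. Let $L$ be least such that $|K|+|O_1|+\dots+|O_L|=L$ in variant (BM), or such that $|K|$ of the sets $O_1,\dots,O_L$ are empty in variant (W). Then calls $1,\dots,L$ are in a round. With $H=K\cup O_1\cup\dots\cup O_L$, call $L+1$ is on $(V\setminus H,A_H,E\setminus H)$, where*
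$$A_H=\Bigl\{\frac{(a-p)|_{V\setminus H}}{(p-a)(H)}\Bigm| a\in A,\ (a-p)(H)<0\Bigr\}. \tag{2}$$

*Proof.* Choose contacts from $K$ as long as possible. In variant (BM), choose them afterwards from the old variables of earlier calls.

Suppose some variable of $K$, or some old variable of an earlier call, has not yet been removed. Then the next call has a point of degree $1$ that vanishes on the exceptional variables of that call, namely the image of $p$ or a unit vector. So this call has $\omega=0$ and $\nu=1$, and its point set is its own companion.

Counting the removed variables shows that this continues exactly up to call $L$, and that the removed set is then $H$. Since $H\supseteq\operatorname{supp}(p-\omega)$, we have $B/H=A_H$. ∎

We say that the variables in $O_i$, $i\le L$, are *held at height $i$*. The other exceptional variables are *free*. Suppose we play a variable held at height $i$ and the round continues. If now $L>i$, then all exceptional variables outside $O_1\cup\dots\cup O_i$ are held at height $i+1$. Otherwise they are all free. In both cases call $L+1$ starts anew. Playing a free variable does not change the sets $O_i$. Note that always $L\ge|K|$.

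**Example 5.2.** Let $A=\{v_1v_2\}$ and $E=\{x\}$. The algorithm announces $\{v_1,v_2,x\}$. If we play $x$, then $x$ is held at height $2$ and the same centre is announced again. After a second play of $x$, the centre is $\{v_1,v_2\}$.

Let $x_1,\dots,x_n\notin\operatorname{supp}(p-\omega)$ be held at the same height, with no variable held higher. A *sweep* plays the last held member of this list until all members are free. We only use sweeps in which $A_H=\emptyset$ while some $x_j$ is held, so that the centre is $H$.

**Lemma 5.3.**

1. *A sweep has at most $(|E|+1)^{|K|+|E|}$ steps. Its moves and the successive sets $O_i$ depend only on $|K|$, the initial sets $O_i$ and the list.*
2. *Its last $n$ moves are $x_n,\dots,x_1$, and at the move $x_j$ the held members of the list are $x_1,\dots,x_j$.*
3. *If the sweep starts with the round, it has at least $|K|$ fresh steps, and each $x_j$ is played at least $|K|$ times with $x_1$ in the centre.*

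*Proof.* The vector $(|O_1|,|O_2|,\dots)$ decreases lexicographically, and $L\le|K|+|E|$. The rule for updating the $O_i$ does not mention the points. This gives (1).

The held members always form an initial segment of the list, with non-decreasing heights. Each move either frees the last of them or makes all members held again. This gives (2).

The height of $x_1$ rises by one each time it is played. Since $L\ge|K|$, each of its first $|K|-1$ plays starts a new round in which all members are held. This gives (3). ∎

The next lemma is a form of the familiar fact that the algorithm is local.

**Lemma 5.4.** *Let $\Gamma'$ arise from a position $\Gamma$ by deleting a set $J$ of exceptional variables, and fix a play from $\Gamma'$. From $\Gamma$, play an arbitrary variable of $J$ whenever the centre contains one. Then the centres avoiding $J$ are those of the fixed play, whose moves can therefore be copied. The resulting play has at least as many fresh steps as the fixed one.*

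*Proof.* Moves in $J$ do not change the other coordinates. By termination, only finitely many occur in a row.

Consider a centre avoiding $J$, and go down the stack. By (1), the pivots of a call in a round agree with $\omega$ on $J$. So $\nu$ is unchanged by deleting $J$, and the contact is valid for $\Gamma'$. Also $O\cap J=\emptyset$. Within a call, a round is determined by its value of $\nu$. Hence the corresponding rounds for $\Gamma$ and $\Gamma'$ began after the same copied move, and they have the same old set. The same then holds for the starts of their current subcalls. In the monomial case, the minimal sets for $\Gamma'$ are the minimal sets for $\Gamma$ that avoid $J$. So the centres agree.

The argument also shows that, if a step of the fixed play is fresh, then a round for $\Gamma$ has begun since the previous copied move. ∎

## 6 Loops

**Definition 6.1.** A *module* is a finite family $M$ of monomials in a set $Y$ of plain variables, with a distinguished *head* $f_0$. Writing $R$ for the support of $f_0$, we require $f(R)\ge|f_0|$ and $|f|>|f_0|$ for all $f\ne f_0$.

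A *configuration* on a set $X$ assigns an integer $\tau_f(x)$ to each $f\in M$ and $x\in X$, with $\tau_{f_0}=0$. An *instance with $q$ pads* is a position with exceptional set $X$ and points $\hat f$, for $f\in M$, such that for some rational $\kappa>0$:

- $\hat f=\kappa f$ on $Y$, and $\hat f_x-(\hat f_0)_x=\kappa\tau_f(x)$ for $x\in X$;
- on a set $\Pi$ of $q$ further plain variables, the *pads*, all $\hat f$ are positive and have the same sum, which is at least $1$;
- no other variable occurs in a point.

An instance has $\nu\ge1$, and by (1) every centre contains $\Pi$. Playing exceptional variables leads to further instances. By termination, we eventually reach a centre without exceptional variables. We then say that the call is *at rest*.

**Lemma 6.2.** *At rest, the centre is $R\cup\Pi$ and all $\tau_f(x)$ are non-negative.*

*Proof.* By (1), a pivot agrees with $\omega$ on $X$. It therefore has least degree on the plain variables, and so it is $\hat f_0$. In Lemma 5.1 we get $H=R\cup\Pi$ and $A_H=\emptyset$. ∎

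**Definition 6.3.** A *program* consists of a finite set of *registers* and a list of modules $M_1,\dots,M_m$ on disjoint sets $Y_i$, whose heads have supports $R_i$. Let $\mathcal Z$ be the group of integer vectors indexed by the registers.

Each $v\in\bigcup Y_i$ has an *effect* $e(v)\in\mathcal Z$, and we put $e(S)=\sum_{v\in S}e(v)$. Each $f\in M_i$ has an integer linear form $\varphi_f$ on $\mathcal Z$. This form is zero for the head $f_0$ of $M_i$, and
$$\varphi_f(e(v))=f_v-(f_0)_v\qquad(v\in Y_i).$$
Put $o_i=e(R_1)+\dots+e(R_{i-1})$. We require $o_{m+1}=0$, and $o_i=0$ whenever $|M_i|>1$. Some variables of effect $0$ may be declared *private*. We write $Z_i$ for the set of non-private variables in the sets $Y_j$, $j\ne i$.

A program will act on exceptional variables that we call *passengers*. Each passenger $x$ carries a vector $\rho(x)\in\mathcal Z$. We write $h(x)$ for the value of the register $h$ in $\rho(x)$.

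**Definition 6.4.** A *cycle* consists of an interlude followed by stages $1,\dots,m$. In the interlude the player is offered finitely many centres containing passengers, and may play any passenger in them. Stage $i$ has two parts:

1. a sweep of all passengers, in any order, whose initial data in Lemma 5.3(1) depend only on $i$;
2. a new call on an instance of $M_i$ with $|Z_i|+2m-1$ pads and configuration $\tau_f(x)=\varphi_f(\rho(x))$, in which the player plays passengers at will until it is at rest.

When a passenger $x$ is played with centre $S$, the vector $\rho(x)$ becomes the sum of $\rho$ over the passengers in $S$. In stage $i$, the vector $o_i+e(S\cap Y_i)$ is added to this sum. A cycle may also contain moves on variables other than passengers; these do not change $\rho$.

**Proposition 6.5.** *For every program there are a module $\mathcal L$ with $2+\sum|M_i|$ monomials and a constant $\gamma$ with the following property. Given $r$ and passengers with vectors $\rho(x)$, there is a configuration on the passengers and two more variables, with entries bounded in absolute value by $\gamma((2m+3)^r+\max\|\rho(x)\|_\infty)$, from every instance of which the player can carry out $r$ cycles.*

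*Proof.* **The module.** Introduce a set $W$ of $m+2$ plain variables, and plain variables $p_{ij}$ for $1\le i,j\le m$. Let $\Pi_i=Z_i\cup\{p_{ij},p_{ji}\mid 1\le j\le m\}$ and $\tilde R_i=R_i\cup\Pi_i$.

The number of passengers and the number of pads of $\mathcal L$ are regarded as part of the program. Let $C_0$ be the bound of Lemma 5.3(1) when $K$ consists of $W$ and these pads, and put $\eta=1/(C_0+2)$.

For $f\in M_i$ we define a point $\tilde f$ by the following exponents, where $j\ne i$. Exponents not listed are $0$, except at $p_{ii}$ and on $W$.

| variable | $v\in Y_i$ | $v\in Z_i$ | $p_{ij}$ | $p_{ji}$ |
|---|---|---|---|---|
| exponent | $\varepsilon f_v$ | $\varepsilon(N+\varphi_f(e(v)))$ | $\varepsilon N$ | $\varepsilon(N-\varphi_f(e(Z_j)))$ |

Here $N$ is so large that the last three entries are positive, and $\varepsilon>0$ is so small that the listed exponents sum to less than $\eta/m$. The exponent at $p_{ii}$ is determined by
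$$\textstyle\sum_j\tilde f(\tilde R_j)=m+1. \tag{3}$$
It exceeds $m$, and $\sum_{j\neq i}\tilde f(\tilde R_j)<\eta$. If $f_0$ is the head of $M_i$, then
$$(\tilde f-\tilde f_0)(S\cup\Pi_j)=\varepsilon\varphi_f(e(S))\qquad\text{for all } j \text{ and } S\subseteq Y_j. \tag{4}$$
For $j\ne i$ this holds because $p_{ji}$ cancels the contribution of $Z_j$. For $j=i$ we need $(\tilde f-\tilde f_0)(\Pi_i)=0$, which follows from the other cases, (3) and $o_{m+1}=0$.

We add two points $P,Q$ supported on $W$. On $W$ all points have evenly spread exponents, with sums
$$P(W)=m+3,\qquad Q(W)=1,\qquad \tilde f(W)=m+2-i+\eta\quad(f\in M_i).$$
After clearing denominators, these points form a module $\mathcal L$ with head $Q$. By (2), a common positive factor is irrelevant, so we suppress it.

**The configuration.** Write $\ell=Q-P$ and $\sigma_f=\tilde f-P$. Define
$$a_0=b_0=m+3,\qquad a_{r+1}=a_r+b_r,\qquad b_{r+1}=(m+1)a_{r+1}+b_r.$$
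On two new exceptional variables $y,z$ we set, for $f\in M_i$,
$$\ell_y=m+2-a_r,\quad \ell_z=m+2+b_r,\quad(\sigma_f)_y=i-\eta,\quad(\sigma_f)_z=i+1-\eta. \tag{5}$$
On each passenger $x$ we choose $\ell_x=0$ and
$$(\sigma_f)_x\ge0,\qquad(\sigma_f-\sigma_{f_0})_x=\varepsilon\varphi_f(\rho(x)). \tag{6}$$
As $b_{r+1}\le(2m+3)b_r$, the size bound can be met.

Let $\Pi$ be the set of pads and let $U=W\cup\Pi\cup\{y,z\}$. All $\sigma_f$ will stay non-negative on exceptional variables, and $\sigma_f(U)$ will stay at least $-\eta$. Because of its exponent at $p_{ii}$, no $\tilde f$ is then a pivot. So the pivot is $P$ or $Q$, and $K=W\cup\Pi$ in Lemma 5.1. In one round we shall play $y$ and $z$ at most $m+1$ times each. They are therefore always held, and $H\supseteq U$.

**Steps in which all $\sigma_f(U)$ are positive.** If the pivot is $P$, then only $Q$ can contribute to (2). If the pivot is $Q$ and $\tilde f$ contributes, then so does $P$, with a componentwise smaller or equal point. So $A_H$ is empty or in the monomial case, and the centre consists of $U$ and passengers. Playing a passenger preserves (6), with the update of $\rho$ prescribed for the interlude. By termination we reach the centre $U$.

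**The stages.** Suppose (5) holds with $r\ge1$. Then $\sigma_f(U)=i-\eta>0$ and $\ell(U)>0$. Play passengers until the centre is $U$. By (1), the pivot of the current round is $P$, and $\ell\ge0$ on all passengers.

As $\ell_y<0$, the variable $y$ lies in $\operatorname{supp}(P-\omega)$, so it has not been played in this round. Neither has $z$, since in a preceding cycle $z$ is played before $y$. Thus $O_1=\{y,z\}$.

Now play $z$. We shall play $z$ again at the end of each stage $j$, with centre $U\cup\tilde R_j$. Since $\sigma_f(W\cup\{y\})=-1$ and $\ell(W\cup\{y\})=-a_r$, at the start of stage $j$ we have, for $f\in M_i$,
$$\sigma_f(U)=i-j-\eta+\sum_{l<j}\tilde f(\tilde R_l),\qquad \ell(U)=m+2+b_r-(j+1)a_r>0.$$
The round with pivot $P$ therefore continues. The variable $y$ is held at height $1$, while $z$ and all passengers are held at height $j+1$.

For $i\ne j$ we have $\sigma_f(U)\ge1-\eta$. For $i=j$ we have $\sigma_f(U)=-c$ with $0<c\le\eta$. By (4) and the condition on $o_j$, the number $c$ is the same for all $f\in M_j$. Hence only the points of $M_j$ can contribute to (2).

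Every passenger was played in the preceding stage or interlude, where $\sigma_f(U)\ge1-\eta$ for $f\in M_j$. So $\sigma_f\ge1-\eta$ on all passengers. A step of the sweep lowers the least of these values by at most $\eta$, so they stay at least $\eta$. Thus $A_H=\emptyset$ while a passenger is held, as a sweep requires.

After the sweep $H=U$. By (2), (4) and (6), the new call is on an instance of $M_j$ with pads $\Pi_j$ and the required configuration. During this call, (1) keeps $\ell$ and all $\sigma_f$ non-negative on passengers. Equation (4) gives the update of $\rho$, with the term $o_j$ contributed by $z$. By Lemma 6.2, the centre at rest is $U\cup\tilde R_j$.

**The return.** After stage $m$ the variable $z$ has been played $m+1$ times. By (3), the values $(\sigma_f)_z$ are again as in (5). Moreover $\ell_z=m+2+b_{r-1}$. Play passengers until the centre is $U$, and then play $y$. Since $\sigma_f(W\cup\{z\})=0$ and $\ell(W\cup\{z\})=b_{r-1}$, we obtain (5) for $r-1$. These moves belong to the next interlude. ∎

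## 7 Two Instructions

From now on the passengers form a list, which the player may rearrange. In *ordered play* one always plays the last passenger in the centre. A *mixing* replaces each value on the list by itself plus a non-negative integer combination of earlier values. Apart from the effects, ordered play acts on $\rho$ by a mixing. We write $[h]$ for the unit vector of a register $h$.

Let $e\in\mathcal Z$ have $h$-component $-1$. The module $\mathrm{Move}(h,e)$ is $\{v,vw\}$, with head $v$, form $\varphi_{vw}=-h$, and effects $e(v)=0$ and $e(w)=e$.

**Lemma 7.1.** *If $h\ge0$ on all passengers, then ordered play of $\mathrm{Move}(h,e)$ results in a mixing of the vectors $\rho(x)+h(x)e$.*

*Proof.* If $\sum_xh(x)\ge1$, then $vw$ is a pivot, and (1) keeps $h$ non-negative. If the sum is $0$, then $v$ is the only pivot and $A_H=\emptyset$, so $w$ is not in the centre. At rest, Lemma 6.2 gives $h\le0$, hence $h=0$. The final vectors are a mixing of the initial ones plus multiples of $e$, and the equation $h=0$ determines these multiples. ∎

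A Move treats all passengers alike. To give them independent values, we need a transfer that the player can interrupt. Some registers will be designated as *gates*.

Let $g$ be a gate, $h$ a register that is not a gate, and $c$ a positive integer. Let $e\in\mathcal Z$ vanish at $h$ and at all gates. The module $\mathrm{Split}(g,h,e)$ is $\{v,\ vu^c,\ vu^cw\}$, with head $v$ and
$$\varphi_{vu^c}=g+h,\quad\varphi_{vu^cw}=g,\qquad e(v)=0,\quad e(u)=c[g],\quad e(w)=[g]-[h]-e.$$
A *token* is a passenger on which all registers other than gates vanish. Let $C$ bound the lengths of the sweeps in this module.

**Lemma 7.2.** *Let the passengers be a token $t$, then possibly further tokens, and then $x_1,\dots,x_n$. Suppose that*

- *$-c\le g(t)<0$, and $g\ge(C+1)c$ on all other passengers;*
- *$h(x_l)\ge G\ge2C+2$ for all $l$.*

*For any $j$ and any integer $N$ with $1\le N\le G/2$, the player can bring $\mathrm{Split}(g,h,e)$ to rest with*
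$$h(x_1)=\dots=h(x_{j-1})=0,\qquad h(x_j)=N.$$
*Afterwards $g,h\ge0$ on all passengers, the further tokens are still tokens, and $t$ is the last passenger.*

*Every other non-gate register that vanishes on $e$ undergoes a mixing on $x_1,\dots,x_n$. This mixing is independent of $j$, of $N$ and of all register values. The new value on $t$ is a sum of at least one of the old values on $x_1,\dots,x_n$, with repetitions allowed.*

*Proof.* The pivot is $v$, and $t\in\operatorname{supp}(\hat v-\omega)$. Sweep the passengers other than $t$. Each step lowers their least $g$-value by at most $c$. So $A_H=\emptyset$ while one of them is held.

By (2), there follows a call on the images of $vu^c$ and $vu^cw$. It has $\nu\ge1$, since $|g(t)|\le c$. Its pivot is the second point, with $K=\{u,w\}$. In this call sweep $x_1,\dots,x_n$, leaving the further tokens held. Each step lowers the least $h$-value by at most $1$. So again $A_H=\emptyset$ while some $x_l$ is held.

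Let $s_l$ be the value of $h(x_l)$ after this sweep. By Lemma 5.3(2), $s_l-s_{l-1}$ is an earlier value of $h(x_l)$. With $s_0=0$, we thus have $s_l-s_{l-1}\ge G-C>N$ for all $l$.

The next call has the single point $(h(x_1),\dots,h(x_n))$, so it is in the monomial case. As this point is integral, each centre of the call is a singleton $\{x_l\}$. Playing $x_l$ lowers $h(x_l)$ by one. It adds only tokens and effects to $\rho(x_l)$.

Continue until $h(x_j)=N$. If the youngest variable is preferred, then by Lemma 5.3(2) the $x_l$ are exhausted in the order of the list. If the oldest is preferred, they are served cyclically, and at least $s_j-N-1\ge s_{j-1}$ full turns have been completed. In both cases $h$ now vanishes on $x_1,\dots,x_{j-1}$.

The next centre contains $t$ and exactly one $x_l$, and $h(x_l)\ge1$. Play $t$ and move it to the end of the list. Now $h(t)\ge0$, and $g\ge0$ on all passengers by (1). The round has ended. In the new round the pivot is $v$ and $A_H=\emptyset$, so one more sweep brings the call to rest.

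The $x_l$ were added to each other only in the three sweeps. By Lemma 5.3(1), the resulting mixing is independent of all values and choices. ∎

## 8 The Lower Bound

**Definition 8.1.** A module has *strength $\psi$ on $n$ variables with $q$ pads* if the following holds for all sufficiently large $s$. There is a configuration on $n$ variables, with entries of absolute value at most $2^s$, such that every instance with $q$ pads admits a play of exceptional variables with at least $2\psi(s)$ fresh steps.

Let $\psi_0(s)=2s$ and $\psi_{k+1}(s)=\psi_k^{(\lfloor\sqrt s\rfloor)}(s)$. These functions are increasing, and $\psi_k(s)\ge2s$. For $s\ge36$ we have $\psi_{k+1}(s)\ge s^2$, and hence $\psi_{k+2}(s)\ge\psi_{k+1}(s^2)\ge\psi_k^{(s)}(s)$. Thus $\psi_{2k}(s)\ge F_k(s)$ for $s\ge36$.

**Theorem 8.2.** *For every $k$ there are $K$ and $n\ge3$ such that, for every $q\ge1$, some module with $K$ monomials has strength $\psi_k$ on $n$ variables with $q$ pads.*

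*Proof.* For $k=0$, take one passenger and the program whose only module is a single monomial in $16$ variables. By Lemma 5.3(3), each cycle has at least $16$ fresh steps. For large $s$, Proposition 6.5 allows $\lfloor s/3\rfloor$ cycles with entries at most $2^s$. This suffices.

Now let $K,n$ be given for $k$, and let $q\geq1$.

**The program.** Put $T=2n(K-1)+1$. We use $n+T$ passengers. The program will contain a module $M$ from the induction hypothesis. Its registers are $\lambda_f$ for the $K-1$ monomials $f$ of $M$ other than the head, gates $g_1,\dots,g_T$, and $h_0,\dots,h_T$. For $M$ we put $\varphi_f=\lambda_f$. The variables of $M$ affect only these registers, as Definition 6.3 dictates.

Let $\mathrm{Add}(e)$ denote two consecutive modules, each a single variable, with effects $e$ and $-e$. Let $\mathrm{Mix}$ denote a single monomial in $\mu$ private variables. The program is:

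1. $\mathrm{Move}(h,-[h])$ for every register $h$ other than $h_0$ and $h_T$;
2. $\mathrm{Move}(h_T,[h_0]-[h_T])$, then $\mathrm{Move}\bigl(h_0,\sum_{i=1}^T([h_i]+e_i)-[h_0]\bigr)$;
3. for $i=1,\dots,T$: $\mathrm{Add}([g_i])$, $\mathrm{Mix}$, $\mathrm{Add}(-(C_1+1)[g_i])$, $\mathrm{Split}(g_i,h_i,e_i)$;
4. $M$, then a single variable with effect $-e(R)$, where $R$ is the support of the head of $M$.

The conditions on the $o_i$ hold. We fix the parameters in the following order.

The number of pads that $M$ receives in a cycle depends only on $K$ and $n$. Choose $M$ of strength $\psi_k$ for this number. This fixes the number of non-private variables of $\mathcal L$. Together with $q$, it gives a bound $C$ for the lengths of all sweeps used below, except those within Mix. Put
$$C_1=(n+T+1)^{4C},\qquad c=C_1(C_1+1),\qquad\mu=(2C+2)c,$$
where $c$ is the exponent used in the Splits.

In part 3, $n$ of the passengers will be *targets* $x_1,\dots,x_n$. By Lemmas 5.3(1) and 7.2, all mixings that the targets undergo from the start of part 3 until the call of $M$ are now determined. Let $C_2$ bound the row sums of their product. Define
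$$D_j=8\Bigl(1+C_2\sum_{l<j}(2D_l+1)\Bigr)\qquad(1\le j\le n).$$
For $j=1,\dots,n$ in turn, and for each register $\lambda_f$, we assign two consecutive indices $i$ to the target $x_j$, with $e_i=D_j[\lambda_f]$ and $e_i=-(D_j+1)[\lambda_f]$ respectively. Finally, $e_T=0$.

Call the list of passengers *$s$-loaded* if

- all register values are non-negative and $h_0=0$;
- $h_T$ vanishes except on the last two passengers;
- $h_T\ge2^s$ on one of these two.

**Claim.** *For large $s$, a cycle that starts from an $s$-loaded list can be played with at least $2\psi_k(s)$ fresh steps, so that it ends with a $\psi_k(s)$-loaded list.*

We use ordered play unless stated otherwise. Let $\tau$ be the configuration for $M$ and $s$ given by Definition 8.1.

*Parts 1 and 2.* By Lemma 7.1, after these parts all gates and $h_0$ vanish. On every passenger we have $h_1=\dots=h_T\ge0$ and
$$\sum_f\lambda_f(x)[\lambda_f]=\sum_ih_i(x)e_i. \tag{7}$$
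The first $T$ passengers are tokens. The other $n$ are the targets. Let $G\ge2^s$ be their largest $h_1$-value, and make a target with this value the first target. After the next sweep, all targets have $h_i\ge G$ for every $i\ge1$. All effects in part 3 preserve (7).

*Part 3.* Consider the $i$-th repetition, and let $t$ be the first remaining token. An $\mathrm{Add}(e)$ consists of four sweeps. It performs a mixing and adds $\alpha_xe$ to each $\rho(x)$, where $1\le\alpha_x\le C_1$.

So after the first Add, $1\le g_i\le C_1$ on all passengers. After Mix, $g_i(t)$ is unchanged, while $g_i\ge\mu$ on the others by Lemma 5.3(3). After the second Add, $-c\le g_i(t)<0$ and $g_i\ge\mu-c$ on the others. The sweep that opens the stage of the Split lowers the latter bound by at most $Cc$.

Hence Lemma 7.2 applies. Its list $x_1,x_2,\dots$ consists of the targets followed by the former tokens; the latter inherit $h_i\ge G$ by the last sentence of that lemma. For $i<T$ we apply the lemma to the target assigned to $i$, with a number $N_i\in[1,G/2]$ to be chosen. For $i=T$ we apply it to the last passenger, with $N_T=1$.

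We choose the $N_i$ so that $\lambda_f(x_j)=\tau_f(x_j)$ when $M$ is called. At that time:

- $h_i(x_j)=0$ if $i$ is assigned to a later target;
- $h_i(x_j)=N_i$ if $i$ is assigned to $x_j$;
- $0\le h_i(x_j)\le C_2G$ if $i$ is assigned to an earlier target.

As all future mixings are determined, the values in the last case are known before the Splits for $x_j$ begin. By (7), for each $f$ it remains to solve an equation
$$D_jN-(D_j+1)N'=\Delta,\qquad\text{where }|\Delta|\le D_jG/8.$$
Choose $N'\in[G/4,G/4+D_j]$ with $N'\equiv-\Delta\pmod{D_j}$, and put $N=N'+(\Delta+N')/D_j$. For large $G$, both numbers lie in $[1,G/2]$.

*Part 4.* When $M$ is called, the targets carry the configuration $\tau$. The register $h_T$ vanishes except on the last two passengers, and is positive on one of them. Let $J$ be the set of the $T$ former tokens; it contains these two.

By the induction hypothesis and Lemma 5.4, the player can force $2\psi_k(s)$ fresh steps while choosing freely within $J$. Whenever both of the last two passengers are in the centre, play the one with the smaller $h_T$-value. Otherwise, if the centre meets $J$, play its last member of $J$. Then $h_T$ stays zero on all other passengers.

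At every fresh step, the smaller of the two values is replaced by their sum. Two such replacements at least double the larger value, so it reaches $2^{\psi_k(s)}$. Ordered play then brings $M$ to rest, where all $\lambda_f$ are non-negative by Lemma 6.2. The last stage preserves this, because $e(R)$ has non-negative entries. This proves the Claim.

**Iteration.** Start with $h_T=2^{\lceil s/2\rceil}$ on the last passenger and all other register values $0$. Take $r=\lfloor\sqrt s\rfloor+1$ in Proposition 6.5. For large $s$, the entries of the configuration are at most $2^s$ in absolute value. After one cycle the list is $s$-loaded. Hence the last cycle has at least $2\psi_{k+1}(s)$ fresh steps. The number of monomials of $\mathcal L$ and the number $n+T+2$ of exceptional variables do not depend on $q$. ∎

**Proof of the Main Theorem.** It remains to create the exceptional variables. We may assume $k\ge1$. Let $M$ have strength $\psi_{2k+2}$ on $x_1,\dots,x_n$ with one pad, and let $\tau$ be its configuration for $s$. With new variables $v,\pi$, consider the ideal generated by
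$$p=v^2x_1\cdots x_n\qquad\text{and}\qquad v\,\pi\,f\prod_jx_j^{N+\tau'_f(x_j)}\quad(f\in M).$$
Here $\tau'$ is a configuration to be chosen, and $N$ exceeds $\max|\tau'|$ by a sufficiently large constant.

The pivot is $p$. Play $x_1,\dots,x_n$ in turn. Each of these moves ends a round, and by Lemma 5.1 each centre is $\{v,x_1,\dots,x_n\}$. Then sweep $x_1,\dots,x_n$. By the choice of $N$, the other points exceed $p$ by at least $1$ at every $x_j$ throughout. So $A_H=\emptyset$ until $H=\{v\}$.

The next call is on an instance of $M$ with the pad $\pi$. Its configuration arises from $\tau'$ by a fixed unimodular matrix. Choose $\tau'$ so that it is $\tau$.

The generators have degree $O(2^s)$, and there is a play with at least $F_{k+1}(s)$ steps. For large $d$, put $s=\lfloor\frac12\log_2d\rfloor$. Then the degrees are at most $d$, and $F_{k+1}(s)\ge F_k(2^{2^s})\ge F_k(d)$. Proposition 2.3(1) completes the proof. ∎

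**Proof of Corollary 3.1.** Let $I=(m_1,\dots,m_K)$ be an ideal from the Main Theorem for $k+1$, of degree at most $d/(2K+1)$. With three new variables, put
$$\Phi=z_0^{K+1}+z_1^{K+1}+z_2^{K+1}+\sum_{j=1}^Km_j^{\,j+1}z_0^{K-j}.$$
This polynomial has degree at most $d$ and maximal multiplicity $K+1$. The polynomial $\Phi-z_1^{K+1}$ is squarefree, so $\Phi$ is irreducible by Eisenstein's criterion.

The algorithm starts without exceptional divisors, and may take $z_0=0$, $z_1=0$ and $z_2=0$ as its first three hypersurfaces of maximal contact. The coefficient ideal on their intersection is equivalent to $\sum_j(m_j^{j+1},j+1)$, and hence to $(I,1)$. So the first reduction of the maximal multiplicity carries out the canonical resolution of $(I,1)$. For large $d$ this takes at least $F_{k+1}(\lfloor d/(2K+1)\rfloor)\ge F_k(d)$ blow-ups. ∎

## 9 Conclusion

We have shown that the canonical resolution algorithm has no primitive recursive bound on its number of blow-ups. As with Knuth–Bendix orders, the Ackermannian growth allowed by the lexicographic termination proof does occur. The Grzegorczyk class in [2] must therefore grow with the dimension.

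Several questions remain. Our dimension grows quickly with $k$, so we have not determined the exact class for a given dimension. Lemma 7.2 uses that the monomial case is decided by age, and we do not treat rules that compare exponents first. Finally, the lower bound concerns this algorithm. It does not rule out short resolutions obtained by other methods.
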